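\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\UU}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\Is}{\mathrm I^\sharp}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\KR}{\mathrm{KR}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Mg}{\mathrm{Mg}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
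\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

\title{\large\bf Foams, Cubes and $\SU(N)$-Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kronheimer and Mrowka associated an $\SU(N)$-instanton Floer homology group to every link, and proposed that it is related to $\mathfrak{sl}(N)$ Khovanov--Rozansky homology. In this paper it is shown that, for every $N$, there is a spectral sequence with coefficients in $\Z/2$ from the Khovanov--Rozansky homology of the mirror image of a link to this Floer homology. The proof extends the Floer theory to labelled webs and foams and establishes a skein exact triangle in every rank. The Floer homology of every planar web is then computed. In this computation, the Robert--Wagner formula for closed foams arises from localization on a moduli space of flat connections. The instanton corrections to the Khovanov--Rozansky differential are also determined: they replace the polynomial $x^N$ by a Chebyshev polynomial.
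\end{abstract}

\tableofcontents

\section{Introduction}

In 2008, Kronheimer and Mrowka attached to a link $L\subset S^3$ one instanton Floer homology group for each integer $N\geq2$ \cite{KM1}. Their starting point is the space $R(L)$ of homomorphisms from $\pi_1(S^3\setminus L)$ to $\UU(N)$ which send every meridian to a conjugate of $\mathrm{diag}(-1,1,\dots,1)$. Multiplying the meridians by $e^{\pi i/N}$ turns these into $\SU(N)$-representations. The space $R(L)$ is the critical set of a Chern--Simons functional for singular connections on $S^3\#T^3$, and we write $\Is_N(L)$ for the Morse homology of this functional.\footnote{This is the framed group of \cite{KM1} defined with the enlarged gauge group. As in \cite{KM2,KM3,KM5}, singular connections are treated as orbifold connections with cone angle $\pi$.} For the unknot one obtains the homology of $\CP^{N-1}$, which is also the value of the Khovanov--Rozansky homology $\KR_N$ \cite{KR}. Kronheimer and Mrowka proposed that $\Is_N$ should be related to $\KR_N$ in the way that $\Is_2$ is related to Khovanov homology. For $N=2$ they went on to construct a spectral sequence
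\begin{equation}\label{rank-two}
 \mathrm{Kh}(\overline L)\Longrightarrow \Is_2(L),
\end{equation}
where $\overline L$ is the mirror image of $L$, and they deduced that Khovanov homology detects the unknot \cite{KM2}.

Several results support the proposal in higher rank. Lobb and Zentner \cite{LZ} and Grant \cite{Gr} related representation spaces of planar graphs to the $\mathfrak{sl}(N)$ graph polynomial of \cite{MOY}. Wang compared coloured $\mathfrak{sl}(N)$ homology with the cohomology of representation spaces for some small links \cite{Wa}. Xie studied the degree two operator on $\Is_N(L)$ defined by a point of $L$ \cite{Xie}. The closest result is in rank three. Extending their $\mathrm{SO}(3)$ theory \cite{KM3,KM4}, Kronheimer and Mrowka constructed an $\SU(3)$-instanton homology for trivalent graphs, proved skein triangles for it, and computed its dimension for planar graphs \cite{KM5}. That computation uses an eigenspace decomposition which is particular to rank three.

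There are two obstacles to generalizing \eqref{rank-two}. The first concerns the skein triangle. For $N=2$, its cobordisms are quotients of those in Floer's surgery triangle. Culler, Daemi and Xie found that in rank $N$ the surgery triangle should be replaced by an exact $(N+1)$-gon \cite{CDX}. They proved this for $N\leq4$, the restriction being caused by reducible instantons. We shall see that the skein triangle remains a triangle for all $N$, because the only instanton which contributes to it is the sum of an instanton of rank two and a trivial connection. The second obstacle is that the vertices of the Khovanov--Rozansky cube are planar graphs rather than unlinks. Their representation spaces are singular in general, so their Floer homology cannot be read off from the critical set.

\subsection{Statement of Results}

All homology groups in this paper have coefficients in $\F=\Z/2$. We normalize $\KR_N$ so that $\KR_2$ is Khovanov homology.

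\begin{theorem}\label{main}
For every $N\geq2$ and every oriented link $L\subset S^3$, there is a spectral sequence which starts at $\KR_N(\overline L)$ and converges to $\Is_N(L)$.
\end{theorem}

To prove this we extend $\Is_N$ to \emph{webs}. These are trivalent graphs whose edges are labelled by positive integers, with labels $a$, $b$, $a+b$ at each vertex. The holonomy around an edge with label $a$ is an involution whose $(-1)$-eigenspace has dimension $a$. Let $B$ be the tangle in which two strands with label $1$ merge into an edge with label $2$ and then separate again.

\begin{theorem}\label{triangle}
Let $K_+$, $K_-$, $K_\parallel$ and $K_B$ be webs which agree outside a ball. Suppose that inside the ball they are a positive crossing of two strands with label $1$, a negative crossing, the oriented smoothing, and $B$. For every $N\geq2$ there are exact triangles of cobordism maps
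\begin{gather*}
 \cdots\to\Is_N(K_+)\to\Is_N(K_B)\xrightarrow{\ \mathrm{unzip}\ }\Is_N(K_\parallel)\to\Is_N(K_+)\to\cdots,\\
 \cdots\to\Is_N(K_-)\to\Is_N(K_\parallel)\xrightarrow{\ \mathrm{zip}\ }\Is_N(K_B)\to\Is_N(K_-)\to\cdots.
\end{gather*}
\end{theorem}

Robert and Wagner \cite{RW} constructed a functor $\cF_N$ from planar webs and foams to graded vector spaces, and $\KR_N$ is obtained by applying it to a cube of resolutions. This functor is the leading term of instanton homology.

\begin{theorem}\label{planar}
For every planar web $\Gamma$, the space $\Is_N(\Gamma)$ has a finite filtration such that
\[
 \gr\Is_N(\Gamma)\cong\cF_N(\Gamma),
\]
naturally with respect to planar foams. In particular, $\dim\Is_N(\Gamma)$ is the value at $q=1$ of the $\mathfrak{sl}(N)$ graph polynomial of $\Gamma$.
\end{theorem}

The next statement includes links whose components are coloured by arbitrary exterior powers of $\CC^N$.

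\begin{cor}\label{coloured}
Every oriented web $K\subset S^3$ satisfies $\dim\Is_N(K)\leq\dim\KR_N(\overline K)$.
\end{cor}

The lower order terms in Theorem \ref{planar} come from instantons of positive energy, and we can determine their effect on the cube of resolutions. Every monic polynomial $P\in\F[x]$ of degree $N$ defines a deformation $\KR_P$ of $\KR_N$, in which the unknot has homology $\F[x]/(P)$.

\begin{theorem}\label{chebyshev}
Let $P\in\F[x]$ be the Chebyshev polynomial defined by
\[
 P(u+u^{-1})=u^N+u^{-N}.
\]
For a closed braid diagram of $L$, the cube of resolutions gives a spectral sequence which converges to $\Is_N(L)$ and whose second page is $\KR_P(\overline L)$.
\end{theorem}

If $N$ is a power of $2$, then $P=x^N$ and this page is $\KR_N(\overline L)$ itself. Chebyshev polynomials also describe the points of the Coulomb branch of $\SU(N)$ gauge theory at which $N-1$ monopoles become massless \cite{DS}.

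We do not prove these results over $\Z$. That would require coherent orientations of the moduli spaces associated with foams.

\subsection{Outline of Contents}

Section \ref{algebra} collects the algebraic input. Sections \ref{topology} and \ref{geometry} describe the cobordisms and the families of metrics. These come from \cite{KM2,KM4}, with one change: the cut which carries a family of reducible flat connections is replaced by a $3$-torus. Section \ref{moduli} contains the index formulas and determines the moduli spaces which we need. Two ideas there are taken from \cite{CDX}: controlling reducible instantons by an anti-self-dual metric, and expressing the final count as the degree of a holonomy map.

In Section \ref{floer} we evaluate closed foams and prove Theorem \ref{triangle}. Robert and Wagner noticed that, for theta foams, their formula is a localization formula on a flag manifold. We show that for every closed foam of degree zero it computes an instanton invariant by localization. A similar comparison was proposed for the $\mathrm{SO}(3)$ theory in \cite{KhR}. Theorems \ref{main} and \ref{planar} and Corollary \ref{coloured} are proved in Section \ref{proofs}, and Theorem \ref{chebyshev} in Section \ref{deformation}. The proof of one gluing statement is postponed to Section \ref{gluing}.

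\subsection{Conventions}

We fix $N\geq2$ and write $\Is$ and $\cF$ for $\Is_N$ and $\cF_N$. Edges and facets with label $1$ are called \emph{thin}. Both theories assign zero to a web or foam with a label greater than $N$. If $W$ is a tangle, then $\overline W$ is the same tangle in the oppositely oriented ball, and $W\cup\overline W$ is its \emph{double}.

We use the standard analysis of orbifold instantons without proof: Uhlenbeck compactness, transversality for irreducible connections by holonomy perturbations, and gluing of regular solutions \cite{DK,Don,KM1,KM3,KM5}. The hypotheses of this analysis which depend on $N$ and on the labels are verified in Subsection \ref{definition}.

\section{Homological Algebra of the Skein Cube}\label{algebra}

\subsection{Triangles and Filtrations}

\begin{lemma}[{\cite[Lemma 4.2]{OS}}]\label{detection}
For $j\in\Z$, let $f_j:C_j\to C_{j+1}$ be a chain map and let $g_j$ be a null-homotopy of $f_{j+1}f_j$. Suppose that $f_{j+2}g_j+g_{j+1}f_j$ is a quasi-isomorphism for all $j$. Then the maps $f_j$ induce an exact sequence in homology. Moreover, $C_0\oplus C_1\oplus C_2$ with the differential $d+f_0+f_1+g_0$ is acyclic.
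\end{lemma}

\begin{lemma}\label{two-filtrations}
Let $C$ be a finite dimensional filtered complex, with first page $E_1=\bigoplus_hE_1^h$. Suppose that the spaces $E_1^h$ have finite increasing filtrations which are preserved by $d_1$. Then there is a spectral sequence from $H(\gr E_1,\gr d_1)$ to $H(C)$.
\end{lemma}

\begin{proof}
Cancel the part of the differential which preserves $h$. This replaces $C$ by the space $E_1$ with a differential $d_1+d_2+\cdots$, where $d_k$ raises $h$ by $k$. Split the second filtration to obtain a grading $q$, and let $M$ exceed the difference of any two values of $q$. Then $\gr d_1$ raises $Mh-q$ by exactly $M$, and every other component of the differential raises it by more. Now filter by $Mh-q$.
\end{proof}

\subsection{Planar Webs and Foams}

A \emph{planar web} is an oriented web in $\R^2$, possibly with circles, whose labels form a flow. A \emph{planar foam} is a cobordism between planar webs in $\R^2\times[0,1]$, as in \cite{RW}. Its strata are facets with a label $a$, seams along which facets with labels $a,b,a+b$ meet, and tetrahedral points at which facets with labels $a,b,c,a+b,b+c,a+b+c$ meet. We allow dots on thin facets only. Nothing is lost, since the decorations of thicker facets in \cite{RW} can be produced by blisters made of dotted thin facets.

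Foams have a degree which is additive under composition. For a closed foam $\Phi$ with $m$ dots,
\begin{equation}\label{degree}
 \deg\Phi=2m-\sum_s\chi_c(s)\,d_s.
\end{equation}
Here $s$ runs over the open strata and $\chi_c$ is the compactly supported Euler characteristic. The number $d_s$ is the complex dimension of the manifold of mutually orthogonal subspaces of $\CC^N$ with dimensions $(a)$, $(a,b)$ or $(a,b,c)$, according to the type of $s$.

A \emph{colouring} $c$ of a foam assigns to each facet with label $a$ a subset of $\{1,\dots,N\}$ with $a$ elements, so that at each seam one subset is the disjoint union of the other two. Colourings of webs are defined in the same way. The facets which carry exactly one of $i$ and $j$ form a closed orientable surface $\Phi_{ij}(c)$. Modulo $2$, the Robert--Wagner evaluation is
\begin{equation}\label{RW-formula}
 \langle\Phi\rangle=\sum_c\frac{\prod_{\text{dots }p}X_{c(p)}}{\prod_{i<j}(X_i+X_j)^{\chi(\Phi_{ij}(c))/2}}.
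\end{equation}
It is a symmetric polynomial of degree $\deg\Phi$, where $\deg X_i=2$. The equivariant state space of $\Gamma$ is generated, over the ring of symmetric polynomials, by foams from $\emptyset$ to $\Gamma$. The relations are the kernel of the pairing \eqref{RW-formula} with foams from $\Gamma$ to $\emptyset$. Specializing $\prod_i(x+X_i)$ to a polynomial $P$ gives a vector space $\cF_P(\Gamma)$, and $\cF(\Gamma)$ is the case $P=x^N$.

Consider tangles with labels $(k,1)$ at both the bottom and the top. Let $\Id_k$ consist of two vertical strands. Let $\Mg_k$ merge the strands into one edge and split it again. Let $\Sq_k$ be the square in which a thin strand leaves the left strand, forms the tangle $B$ with the right strand, and returns.

\begin{theorem}[\cite{RW}]\label{MOY}
The equivariant state space of $\Gamma$ is graded free, and its rank is the number of colourings of $\Gamma$. The relations of \cite{MOY} lift to direct sum decompositions given by homogeneous local foams. In particular:
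\begin{itemize}
\item[(i)] a circle with label $a$ is a sum of $\binom Na$ copies of the empty web;
\item[(ii)] a digon with sides $a,b$ on an edge with label $a+b$ is a sum of $\binom{a+b}a$ copies of that edge, and a digon with sides $b,a+b$ on an edge with label $a$ is a sum of $\binom{N-a}b$ copies of that edge;
\item[(iii)] the two ways of merging three adjacent strands are isomorphic, and so are the two ways of splitting;
\item[(iv)] $\Sq_k$ is the sum of $\Mg_k$ and $k-1$ copies of $\Id_k$.
\end{itemize}
\end{theorem}

We suppress the shifts of grading. By freeness, $\cF_P(\Gamma)$ is filtered with associated graded space $\cF(\Gamma)$. Foams from $\Gamma$ to $\emptyset$ separate the elements of $\cF(\Gamma)$. Indeed, their common kernel is a subfunctor, so its graded dimension satisfies the relations of \cite{MOY}. It vanishes on the empty web, and these relations determine it \cite{Wu}.

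\subsection{Khovanov--Rozansky Homology}\label{KR-review}

Let $K$ be a diagram of an oriented web in which only thin edges cross. Replace each positive crossing by the zip foam from the oriented smoothing to $B$, and each negative crossing by the unzip foam in the other direction. Both foams have degree $1$. Applying $\cF$ or $\cF_P$ to the resulting cube gives a complex with homology $\KR_N(K)$ or $\KR_P(K)$. The definition extends to crossings with arbitrary labels, and up to shifts of grading it is invariant under Reidemeister moves and under sliding a vertex over or under a strand \cite{Wu,QR,ETW}; see also \cite[Section 2]{Wa}.

On $n$ thin strands, let $B_i$ be the tangle $B$ placed on strands $i$ and $i+1$. The resolutions of a closed braid are the closures $\widehat w$ of words $w$ in these letters. If $w$ has no repeated letter, then $\widehat w$ is reduced to the empty web by removing digons and circles. The next lemma is a form of the induction on braid graphs used in \cite{Ra}, where it is attributed to Wu.

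\begin{lemma}\label{trace}
Let $t$ be a rational valued function on words which is invariant under cyclic permutation. Suppose that its linear extension vanishes on the two-sided ideal generated by
\[
 B_i^2-2B_i,\qquad B_iB_j-B_jB_i\ \ (|i-j|>1),\qquad B_iB_{i+1}B_i-B_i-B_{i+1}B_iB_{i+1}+B_{i+1}.
\]
If $t$ vanishes on all words without a repeated letter, then $t=0$.
\end{lemma}

\begin{proof}
With $B_i=1+s_i$, these relations present the group algebra $\Q[S_n]$. Thus $t$ is a class function on $S_n$. Every conjugacy class contains a product of distinct simple transpositions, and such a product is a linear combination of words without a repeated letter.
\end{proof}

\section{Topology of the Skein Triangle}\label{topology}

\subsection{Bifolds}

In the gauge theory we use webs in $3$-manifolds and foams in $4$-manifolds, with the same conditions on labels as above. Orientations of edges and facets play no role. Such a web or foam is the singular set of an orbifold, called a \emph{bifold} in \cite{KM3}. Its local group is $\Z/2$ along a facet, $(\Z/2)^2$ along a seam, and $(\Z/2)^3$ at a tetrahedral point. At a seam, each of the three non-trivial elements belongs to one of the three facets.

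We place our webs in a ball in $T^3=S^1\times T^2$ which misses some fibre $\{\mathrm{pt}\}\times T^2$, and our foams in the product of this ball with an interval. Suppose that $Z$ is a $4$-ball in this product whose boundary is transverse to the foam. Join $Z$ to a fibre by an arc which misses the foam, and let $Z^\sharp$ be a regular neighbourhood of the union. Then $Z^\sharp\cong D^2\times T^2$. Its boundary is a copy of $T^3$ which contains the same web as $\partial Z$.

\subsection{Rational Tangles and Cobordisms}\label{cobordisms}

Consider a crossing of two thin edges in a ball $B^3$. The double cover of $\partial B^3$ branched at the four ends is a torus $\mathbb T$. The crossing and its two smoothings are rational tangles, whose slopes in $\mathbb T$ have pairwise intersection numbers $\pm1$. Arrange these slopes in a $3$-periodic sequence $\lambda_j$, where $\lambda_0$ belongs to the crossing. In the strip $\R\times[0,1]$, let $e_j=[j-\frac12,j+\frac12]\times\{0\}$. Form a $4$-manifold from $\R\times[0,1]\times\mathbb T$ by collapsing the circles of slope $\lambda_j$ over $e_j$. This is the sequence of $2$-handle cobordisms in Floer's triangle. The preimage $\widetilde D_j$ of $e_j$ is a sphere, and we choose the cyclic order of the slopes so that its self-intersection is $-1$.

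The quotient by the involution $-1$ of $\mathbb T$ is $\R\times B^3$. The branch locus $\Sigma$ is a sequence of saddles between the three rational tangles. The image $D_j$ of $\widetilde D_j$ is a disc with boundary on $\Sigma$, and it meets $\{j\}\times B^3$ in an arc joining the two strands. Give $\Sigma$ the label $1$. Add to it, with label $2$, the discs $D_j$ for which $\lambda_j$ is the slope of the unoriented smoothing. The result is a foam, and we write $T_j$ for its slice at time $j$.

The tangle $T_0$ is the crossing, while $T_1$ and $T_2$ are $B$ and the oriented smoothing in some order. The foam from $T_1$ to $T_2$ is a saddle with half of a disc attached, so it is the unzip or the zip. The surface $\Sigma$ is the one used in \cite{KM2}. As in that paper, the order of $T_1$ and $T_2$ is opposite to the order in Khovanov's cube. Thus a positive crossing gives the unzip and a negative crossing gives the zip.

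\subsection{Cuts}

The quotient of $\overline{\CP}^2$ by complex conjugation is $S^4$. Let $\Psi\subset S^4$ consist of the branch locus $\RP^2$ with label $1$ and the image of one coordinate line $H$ with label $2$. Without labels, this is one of the foams studied in \cite{KM4}. Its seam is a projective line in $\RP^2$, and it has a single thin facet. There is an orbifold double cover
\[
 \pi:\widetilde X\to(S^4,\Psi),
\]
where $\widetilde X$ is $\overline{\CP}^2$ with cone angle $\pi$ along $H$.

Let $Z_j$ be a regular neighbourhood of $D_j$, with boundary $S_j$. For a fixed $j$, let $Z$ be a regular neighbourhood of $D_{j+1}\cup D_{j+2}$ which contains $Z_{j+1}$ and $Z_{j+2}$. Let $C$ be the $4$-ball $[0,1]\times B^3$ with the product foam $[0,1]\times T_j$.

\begin{lemma}\label{pieces}
\begin{itemize}
\item[(i)] $Z_j$ is a ball. The web in $S_j$ is a thin unknot or a theta web with labels $1,1,2$. Attaching the cone on $S_j$ to $Z_j$ gives $(S^4,\Psi)$.
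\item[(ii)] $Z$ is a ball, and the web in its boundary is the double $\Gamma_j$ of $T_j$. Replacing $Z$ by $C$ turns the foam from $T_j$ to $T_{j+3}$ into the product foam. Moreover, $Z\cup\overline C=(S^4,\Psi)$.
\end{itemize}
\end{lemma}

\begin{proof}
A triangle whose sides carry the three slopes is the moment polygon of $\overline{\CP}^2$, and the involution is complex conjugation. Exactly one side carries a facet with label $2$. The set $Z_j$ lies over a half-disc around $e_j$, whose boundary arc runs from $e_{j-1}$ to $e_{j+1}$. Collapsing this arc to a point gives the triangle. The new vertex is a point of the thin facet or of the seam of $\Psi$, which proves (i).

The set $Z$ lies over a half-disc whose boundary arc runs from $e_j$ to $e_{j+3}$, and $\lambda_j=\lambda_{j+3}$. The ball $C$ lies over a half-disc with the single slope $\lambda_j$. Substituting the second half-disc for the first gives a strip with one slope. Gluing the two together gives the triangle.
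\end{proof}

\section{Geometry of the Skein Triangle}\label{geometry}

\subsection{Families of Metrics}\label{families}

Let $K$ be a web with $n$ chosen crossings of thin edges. For $v\in\Z^n$, let $K_v$ be obtained by putting $T_{v_i}$ in place of the $i^{\rm th}$ crossing. For $v<w$, Subsection \ref{cobordisms} gives a foam from $K_v$ to $K_w$. We write $|v|$ for the sum of the coordinates of $v$.

Suppose that $v<w$ belong to $\{0,1,2\}^n$. The cobordism has a \emph{vertical cut} $Y_u=(T^3,K_u)$ for each $v<u<w$. It also has a \emph{spherical cut} for each $i$ with $w_i-v_i=2$, namely the sphere $S_1$ at the $i^{\rm th}$ crossing. We take $Y_u$ and $Y_{u'}$ to be disjoint when $u<u'$, and the $i^{\rm th}$ sphere to be disjoint from $Y_u$ when $u_i\ne1$. The spheres are mutually disjoint.

A maximal collection of disjoint cuts corresponds to a path from $v$ to $w$ in which each step raises one coordinate by $1$ or $2$. It consists of the intermediate vertices of the path and one sphere for each long step, so it has $|w-v|-1$ members. Stretching along its members gives a cube of metrics. As in \cite{Bl,KM2}, these cubes fit together to form a polytope $G_{vw}$ with one facet for each cut. We choose the metrics inductively, so that the facet of $Y_u$ is the product family $G_{vu}\times G_{uw}$.

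For one crossing we also need the cobordism from $K_j$ to $K_{j+3}$. In the cyclic list
\begin{equation}\label{pentagon}
 Y_{j+1},\quad Y_{j+2},\quad S_{j+1},\quad \partial Z^\sharp,\quad S_{j+2},
\end{equation}
consecutive cuts are disjoint. We obtain a pentagon of metrics. On the side of $\partial Z^\sharp$, the metric outside $Z^\sharp$ is fixed. The metric inside runs through an interval, and is broken along $S_{j+1}$ at one end and along $S_{j+2}$ at the other.

\subsection{An Anti-Self-Dual Metric}\label{metric}

Let $\sigma_1,\sigma_2,\sigma_3$ be the standard coframe of the unit sphere $S^3$. By \cite{Le}, the metric
\begin{equation}\label{lebrun}
 \frac{dr^2}{f}+r^2(\sigma_1^2+\sigma_2^2+f\sigma_3^2),\qquad f=\Big(1-\frac1{r^2}\Big)\Big(1-\frac1{2r^2}\Big),\qquad r>1,
\end{equation}
is K\"ahler and scalar-flat, and hence anti-self-dual. At $r=1$ the Hopf circles collapse, with cone angle $\pi f'(1)=\pi$. After multiplication by $r^{-4}$, the metric extends smoothly over a point at infinity. We obtain a conformal structure on $\widetilde X$, in which $H$ is the sphere $r=1$. It is invariant under conjugation, so it descends to $(S^4,\Psi)$.

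\begin{lemma}\label{regular}
For this conformal structure, the operator $d_A^+$ is surjective for every anti-self-dual (ASD) connection $A$ on an orbifold bundle over $\widetilde X$ or $(S^4,\Psi)$.
\end{lemma}

\begin{proof}
The cokernel is conformally invariant. For the metric \eqref{lebrun}, an element $\omega$ of the cokernel has norm $O(r^{-4})$, and the Weitzenb\"ock formula gives $\nabla_A^*\nabla_A\omega=0$. Thus $|\omega|^2$ is subharmonic and tends to zero at infinity, so it vanishes.
\end{proof}

We now describe an interval of metrics on $Z\cup\overline C=(S^4,\Psi)$. Let $p_0$ and $p_1$ be the points over the vertices of the triangle opposite to $e_{j+1}$ and $e_{j+2}$. They lie over the two ends of the side $e_j$. The sphere $S_{j+1}$ bounds a ball around $p_0$, the sphere $S_{j+2}$ bounds a ball around $p_1$, and both balls contain $\overline C$. The fibres over the interior points of $e_j$ are arcs $\gamma_t\subset D_j$, $0<t<1$, which shrink to $p_0$ and $p_1$ at the two ends. The ball $\overline C$ is a neighbourhood of one of these arcs.

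Make a small change of the conformal structure so that it is flat near $p_0$ and $p_1$. Move $\overline C$ by an isotopy of the bifold so that at time $t$ it is a neighbourhood of $\gamma_t$. As $t\to0$ and $t\to1$, let this isotopy contract the ball around $p_0$ or $p_1$ by dilations. Contracting a ball is conformally the same as stretching a neck along its boundary. Pulling back by the isotopy therefore gives metrics $g_t$, $0\leq t\leq1$, which are broken along $S_{j+1}$ and $S_{j+2}$ at the two ends. For $0<t<1$ they are all conformally equivalent.

\section{Moduli Spaces of Anti-Self-Dual Connections}\label{moduli}

\subsection{Energy and Index}

A Hermitian orbifold bundle $E$ of rank $N$ is \emph{compatible} with a web or foam if the involution of each edge or facet with label $a$ has a $(-1)$-eigenspace of dimension $a$. At a seam, the eigenspaces for the labels $a$ and $b$ are then orthogonal. At a tetrahedral point, the same holds for $a$, $b$ and $c$. So the labels determine all the isotropy representations of $E$.

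The facets with odd labels form a surface. Let $\xi$ be the flat line bundle whose holonomy is given by the linking number modulo $2$ with this surface. Over $S^4$ we require connections on $E$ to have determinant $\xi$. The \emph{energy} $\kappa$ is the Chern--Weil integral of $c_2(E)-\frac{N-1}{2N}c_1(E)^2$. For a complex orbifold bundle $V$, let $\ind(V)$ be the complex index of $d^*+d^+$ coupled to $V$. The index of a connection on $E$ is $\ind(\su(E)\otimes\CC)$.

\begin{lemma}\label{index}
Consider compatible bundles on a closed $4$-dimensional bifold.
\begin{itemize}
\item[(i)] The index of a connection is $4N\kappa$ plus a constant which depends only on the labelled bifold.
\item[(ii)] The energies of two bundles with the same determinant differ by an element of $\frac12\Z$.
\item[(iii)] Let $\Phi\subset S^3\subset S^4$ be a closed planar foam without dots. Then $\kappa\in\frac12\Z$, and the index is
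\[
 4N\kappa-\deg\Phi-(N^2-1).
\]
If a flat line bundle has non-trivial isotropy exactly along a closed surface $\Phi'\subset\Phi$, then its index is $\frac12\chi(\Phi')-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Comparing symbols gives $-2\ind(V)=\chi(V)+\sigma(V)$, where $\chi(V)$ and $\sigma(V)$ are the indices of the de Rham and signature operators coupled to $V$. We apply Kawasaki's theorem \cite{Ka} to both. For the first it gives
\[
 \chi(V)=\sum_s\chi_c(s)\dim V^{G_s},
\]
where $s$ runs over all strata, including the complement of the foam, and $G_s$ is the local group.

In the formula for $\sigma(V)$, a rotation through $\pi$ with normal Euler form $e$ contributes a factor proportional to $\tanh(e/2)$. This has no constant term, so along a $2$-dimensional fixed set only the degree zero part of the equivariant Chern character of $V$ appears. The same is true at isolated fixed points. Hence $\sigma(V)=4\ch_2(V)+\ell(V)$, where $\ell(V)$ depends only on the bifold and on the isotropy representations of $V$. Therefore
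\begin{equation}\label{kawasaki}
 \ind(V)=-2\ch_2(V)-\tfrac12\chi(V)-\tfrac12\ell(V).
\end{equation}
Taking $V=\su(E)\otimes\CC$, for which $\ch_2=-2N\kappa$, proves (i). Taking $V=E$ and using the integrality of the index proves (ii).

In case (iii), reflection in $S^3$ is an orientation reversing diffeomorphism of the bifold which fixes $\Phi$ pointwise. Pulling back by it changes the signs of $\sigma(V)$ and $\ch_2(V)$ and preserves the isotropy representations. So $\ell=0$. Since $\dim\su(E)^{G_s}=N^2-1-2d_s$, both index formulas follow from \eqref{kawasaki} and \eqref{degree}. Finally, replacing each facet with label $a$ by $a$ parallel sheets gives a closed surface in $S^3$, and $\chi(E)$ is $2N$ minus its Euler characteristic. Thus $\chi(E)$ is even, and \eqref{kawasaki} shows that $2\kappa$ is an integer.
\end{proof}

\subsection{Flat Connections}

For a web $K\subset S^3$, let $R(K)$ be the space of homomorphisms from the orbifold fundamental group to $\UU(N)$ which are compatible with the labels. We say that $R(K)$ is \emph{non-degenerate} if it is a manifold whose tangent space at each point is the space of $\su(N)$-valued $1$-cocycles. This holds whenever the group is finite.

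\begin{lemma}\label{small-webs}
Let $\Gamma$ be a planar web which is empty, a circle, a theta graph, a tetrahedron, two circles, or a circle with two digons. Then $R(\Gamma)$ is non-degenerate, and $\dim H_*(R(\Gamma))$ is the number of colourings of $\Gamma$.
\end{lemma}

\begin{proof}
In the first four cases the group is finite and abelian, and $R(\Gamma)$ is a flag manifold. In the last two it is $\Z/2*\Z/2$ or $(\Z/2)^2*_{\Z/2}(\Z/2)^2$. Then $R(\Gamma)$ is a fibre product of two flag manifolds, which submerse onto a point or a Grassmannian. The space of cocycles is the corresponding fibre product of tangent spaces. In all cases the homology lies in even degrees. Its dimension is therefore the number of fixed points of the diagonal torus, and these are the colourings.
\end{proof}

We need one non-planar example. Write $\Sq=\Sq_2$. Let $\Sq^\times$ be obtained from $\Sq$ by replacing its copy of $B$ with a crossing of either sign.

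\begin{lemma}\label{K33}
The space $R(\Sq\cup\overline{\Sq^\times})$ is non-degenerate, and its homology has dimension at most $N(N-1)+N(N-1)(N-2)$.
\end{lemma}

\begin{proof}
Let $a$ be the meridian of the left side of the square, $c$ that of the opposite side, and $b,b'$ those of the lower and upper sides. The labels of $a,b,b'$ are $1$ and the label of $c$ is $2$. The orbifold group of $\Sq$ is generated by these four involutions, subject to the relations that $a$ and $c$ commute with $b$ and $b'$. In cyclic order, the meridians of the ends are
\[
 m_1=ab,\qquad m_2=bc,\qquad m_3=b'c,\qquad m_4=ab'.
\]
The tangle $\Sq^\times$ is a tree whose inner edge is thin. By the Wirtinger presentation, the meridian of this edge is $m_1m_3$ or $m_2m_4$, according to the sign of the crossing. Gluing in this tangle adds the single relation that this meridian is an involution. We treat $m_1m_3=(ac)(bb')$; in the other case $ac$ is replaced by $ca$.

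The new relation is $(ac)^2(bb')^2=1$. Conjugating by $a$ gives $(ac)^{-2}(bb')^2=1$. Hence $z=(ac)^2=(bb')^2$ is a central involution, and the group is finite. This proves non-degeneracy.

Suppose that in some representation $z$ has a non-zero $(-1)$-eigenspace. On this space $a$ anticommutes with $c$, so $a$ has the eigenvalue $-1$ there. The corresponding eigenspace is preserved by the anticommuting involutions $b$ and $b'$, so it has even dimension. This is impossible, because $a$ has label $1$. Thus $z=1$ and every representation is abelian.

The $(-1)$-eigenlines of $b$ and $b'$ lie in the $(-1)$-eigenplane of $c$, and they are orthogonal to the eigenline of $a$. If they are distinct, then $c=bb'$, and the representation is given by three orthogonal lines. If they agree, then $ac$ has label $1$. In that case $c=ab$, and the representation is given by two orthogonal lines. These two flag manifolds have homology of dimensions $N(N-1)(N-2)$ and $N(N-1)$.
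\end{proof}

\subsection{ASD Connections on $\Psi$}

A \emph{framing} of a connection over $S^4$ is a unitary frame, up to scalars, at a base point in the complement of the foam. The group $\UU(N)$ acts on framed connections. Let $\cL$ be the orbifold line bundle on $\widetilde X$ with $c_1(\cL)=\frac12[H]$ and isotropy $-1$ along $H$. It has a unique ASD connection. The rank two bundle $\pi_*\cL$ is compatible with $\Psi$, and its energy is $-\frac12c_1(\cL)^2=\frac18$.

\begin{prop}\label{psi}
A compatible connection on $(S^4,\Psi)$ has energy $\kappa\in\frac18+\frac12\Z$ and index
\[
 4N(\kappa-\tfrac18)-(N-2)^2.
\]
For the metrics $g_t$ with $0<t<1$, the framed moduli space $\widetilde M$ of energy $\frac18$ is regular and consists of the single orbit of $\pi_*\cL\oplus\CC^{N-2}$. Thus
\[
 \widetilde M\cong\UU(N)/(\UU(1)\times\UU(N-2)),\qquad\dim\widetilde M=4N-5.
\]
\end{prop}

\begin{proof}
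For $E=\pi_*\cL\oplus\CC^{N-2}$ we have
\[
 \su(E)\otimes\CC=\xi\oplus\pi_*\cL^2\oplus(\pi_*\cL\oplus\pi_*\cL^{-1})^{\oplus(N-2)}\oplus\CC^{(N-2)^2}.
\]
A line bundle on $\widetilde X$ with trivial isotropy has index $-c_1^2-1$. Non-trivial isotropy along $H$ adds $\frac12\chi(H)+\frac14H\cdot H=\frac34$, by the dimension formula of \cite[Section 2]{KM2}. So $\cL^{\pm1}$ and $\cL^2$ have index $0$. The trivial line bundle has index $-1$ on both $\widetilde X$ and $S^4$, and $\pi_*\CC=\CC\oplus\xi$. Hence $\xi$ has index $0$ too. The total is $-(N-2)^2$, and Lemma \ref{index} gives the first assertion.

Now use the conformal structure of Lemma \ref{regular}, and decompose an ASD connection of energy $\frac18$ into irreducible summands. Since there is only one thin facet, exactly one summand $E'$ has non-trivial isotropy along it. The involution of the other facet is the product of two thin involutions at the seam. So the remaining summands have trivial isotropy everywhere. Their energies are non-negative integers, and therefore they are trivial.

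Thus $E'$ is a compatible bundle of some rank $r\geq2$. It is irreducible and regular, so its index $-(r-2)^2$ is non-negative. Hence $r=2$. The bundle $\su(\pi^*E')$ has trivial isotropy and index $8\cdot\frac14-3=-1$. By Lemma \ref{regular} it has a non-zero parallel section. So $\pi^*E'=\cL'\oplus(\cL')^{-1}$ with $c_1(\cL')^2=-\frac14$, which forces $\cL'=\cL^{\pm1}$. Conjugation exchanges the two summands, and thus $E'=\pi_*\cL$.

The moduli space is compact, because a bubble carries energy at least $\frac12$ by Lemma \ref{index}(ii). By Uhlenbeck compactness and the implicit function theorem, it remains a single regular orbit after the small change of conformal structure made in Subsection \ref{metric}.
\end{proof}

\subsection{The Holonomy Map}\label{holonomy}

Fix $j$ and put $R=R(\Gamma_j)$. If $T_j$ consists of two arcs, then $R$ is the space of pairs of lines $\ell_1,\ell_2$ in $\CC^N$. If $T_j=B$, then $R$ is the space of triples consisting of a plane and two lines $\ell_1,\ell_2$ in it. Here $\ell_1$ and $\ell_2$ belong to a choice of one thin edge at each vertex of $B$. In both cases $\dim R=4N-4$, and $H^*(R)$ is generated by the first Chern classes of the eigenline bundles of the thin edges. The orbits of $\UU(N)$ are classified by the angle $\vartheta\in[0,\frac\pi2]$ between $\ell_1$ and $\ell_2$. For $0<\vartheta<\frac\pi2$, the stabilizer is conjugate to $\UU(1)\times\UU(N-2)$.

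Put the base point in $\overline C$. Any framed connection on $\overline C$ determines an element $h$ of $R$, as follows. Take the eigenlines at the two ends of the arc $\gamma_t$, transport them along the arc to its midpoint, and then transport them to the base point. If $T_j=B$, the arc lies in the facet with label $2$, and parallel transport along it preserves the eigenplane. For the family $g_t$ we obtain an equivariant map
\[
 h:(0,1)\times\widetilde M\to R.
\]

\begin{prop}\label{degree-one}
The angle $\vartheta(t)$ of $h(t,\cdot)$ tends to $0$ at one end of the interval and to $\frac\pi2$ at the other. A generic point of $R$ is a regular value of $h$ with an odd number of preimages.
\end{prop}

\begin{proof}
As $\gamma_t$ shrinks to $p_i$, the lines $\ell_1$ and $\ell_2$ converge to eigenlines of the isotropy representation at $p_i$. They are equal if they come from the same local thin facet at $p_i$, and orthogonal otherwise.

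Suppose that $T_j$ consists of two arcs. One of the points $p_i$ lies in the thin facet, and there the limit is $0$. At the other point, $\partial D_j$ crosses the seam transversely in $\RP^2$. The ends of $\gamma_t$ approach it along $\partial D_j$ from opposite sides, so the limit is $\frac\pi2$.

Suppose that $T_j=B$. Then $\partial D_j$ is the seam, and the ends of $\gamma_t$ run along its two halves from $p_0$ to $p_1$. Each end carries a choice of a side of the seam in $\RP^2$. Since the seam is one-sided, the two choices agree at exactly one of $p_0$ and $p_1$.

It follows that a regular value in $(0,\frac\pi2)$ is taken by $\vartheta(t)$ an odd number of times. At each of these times, $h(t,\cdot)$ is an equivariant map between orbits with conjugate stabilizers, so it is a diffeomorphism onto its image.
\end{proof}

\section{Floer Homology and the Skein Triangle}\label{floer}

\subsection{$\SU(N)$-instanton Floer Homology of Webs}\label{definition}

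Our manifolds have the form $\Omega\times T^2$, where $\Omega$ is a circle or a surface. Fix a line bundle $\delta$ of degree one on $T^2$, with a connection. We use connections on compatible bundles whose determinant is the product of $\delta$, $\xi$ and a connection pulled back from $\Omega$. Two connections are identified if they become isomorphic after tensoring with a line bundle with connection pulled back from $\Omega$. For $\Omega=S^1$, this amounts to enlarging the determinant one gauge group by $H^1(S^1;\Z/N)$, as in \cite{KM1}. The words flat and ASD refer to the trace-free part of the curvature.

Floer homology is constructed for $\SU(N)$ and links in \cite{KM1}, and for bifolds in \cite{KM3,KM5}. The construction requires three facts about the bundles.
\begin{itemize}
\item[(a)] \emph{There are no reducible critical points.} The bundle of degree one on $T^2$ has a unique flat connection, which is irreducible and non-degenerate. So $T^3$ has a unique critical point $\theta$, which is non-degenerate and has only scalar automorphisms. For a web $K$, the critical set is $R(K)$, and the kernel of the Hessian is the space of cocycles.
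\item[(b)] \emph{The index determines the energy.} By Lemma \ref{index}(i), two connections with the same limits satisfy $\ind-\ind'=4N(\kappa-\kappa')$.
\item[(c)] \emph{Bubbles have codimension at least four.} The labels determine the isotropy representations, so an Uhlenbeck limit is again compatible. By Lemma \ref{index}(ii), applied to the suspension of the link of the point, a bubble has energy at least $\frac12$. It lowers the index by at least $2N\geq4$.
\end{itemize}
We obtain a finite dimensional complex $\fC(K)$ with homology $\Is(K)$. Trajectories from $\theta$ to itself have energy in $\frac1N\Z$, and $\Is(\emptyset)=\F$.

To define a dot at a point $p$ of a thin facet, join $p$ by an arc to a fibre $T^2$. Let $\ell_p$ be the $(-1)$-eigenline at $p$, and let $\mathcal D$ be the determinant line of the $\bar\partial$-operator of $E$ on this fibre. This operator has index one, so scalars act with weight one on both lines. Hence $\ell_p\otimes\mathcal D^{-1}$ descends to the space of irreducible connections. We cut down the moduli spaces by a generic section which depends only on the connection near the arc and the fibre. These sets are disjoint for different dots, so a bubble affects at most one dot. After cutting down, bubbles still have codimension at least $2N-2\geq2$.

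The usual arguments now give the following properties.

\begin{prop}\label{package}
\begin{itemize}
\item[(i)] $\Is$ is a functor on webs and isotopy classes of dotted foams. The composition law also holds when $\Omega$ is a planar surface with several incoming circles, or none.
\item[(ii)] Let $G$ be a polytope of metrics whose facets are broken along copies of $T^3$. Counting solutions over $G$ gives a map $f_G$, and $df_G+f_Gd$ is the sum of the maps of the facets. The map of a facet is the composite of the maps of its two pieces.
\item[(iii)] If $R(K)$ is non-degenerate, then $\dim\Is(K)\leq\dim H_*(R(K))$.
\end{itemize}
\end{prop}

For a foam $\Phi$ from $\emptyset$ to $\Gamma$, we write $[\Phi]\in\Is(\Gamma)$ for the image of the generator. If $\Phi$ is closed, then $[\Phi]\in\F$.

\begin{lemma}\label{locality}
Suppose that a $4$-ball $Z$ meets a foam $\Phi:K\to K'$ in a foam $\Phi_0$ with boundary $\Gamma$. There is a bilinear map $\Theta:\Is(\Gamma)\times\Is(K)\to\Is(K')$, depending only on the part of $\Phi$ outside $Z$, such that $\Is(\Phi)=\Theta([\Phi_0],\cdot)$.
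\end{lemma}

\begin{proof}
Cut along $\partial Z^\sharp$. The outer piece is the product of a pair of pants and $T^2$, and it defines $\Theta$. The inner piece is the composite of $D^2\times T^2$ and a cylinder containing $\Phi_0$. It contributes $c[\Phi_0]$, where $c\in\F$ is the invariant of $D^2\times T^2$. For the empty foam the composite is the identity map, so $c=1$.
\end{proof}

Thus a linear relation between classes $[\Phi_0]$ holds inside every larger foam.

\subsection{Evaluation of Closed Foams}

Let $\Phi\subset S^4$ be a closed foam with $m$ dots. If it has no compatible bundle, then $[\Phi]=0$. Otherwise its energies lie in $\kappa_0+\frac12\Z$ for a unique $\kappa_0\in[0,\frac12)$. Let $\widetilde M(\Phi)$ be the framed moduli space of energy $\kappa_0$. It is compact, but it need not be regular. Its formal dimension $d$ is the index plus $N^2-1$. Transporting $\ell_p$ to the base point gives an equivariant map from the space of framed connections to $\CP^{N-1}$. Let $x_p$ be the pull-back of the first Chern class of the tautological bundle. The next result is proved in Section \ref{gluing}.

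\begin{prop}\label{chart}
\begin{itemize}
\item[(i)] If $2m<d+4$ and $2m\neq d$, then $[\Phi]=0$.
\item[(ii)] There are a $\UU(N)$-manifold $U$ of finite dimension, a representation $V$, and an equivariant map $s:U\to V$ with zero set $\widetilde M(\Phi)$. At a zero, the kernel and cokernel of $ds$ are the deformation and obstruction spaces of the framed instanton. The manifold $U$ maps equivariantly to the space of framed connections. If $2m=d$, then
\begin{equation}\label{euler}
 [\Phi]=\int_Us^*\mathrm{Th}(V)\cdot\prod_px_p,
\end{equation}
where $\mathrm{Th}(V)$ is the Thom class modulo $2$.
\end{itemize}
\end{prop}

\begin{theorem}\label{evaluation}
Let $\Phi$ be a closed planar foam with dots. If $\deg\Phi=0$, then $[\Phi]=\langle\Phi\rangle$. If $\deg\Phi<4$ and $\deg\Phi\ne0$, then $[\Phi]=0$.
\end{theorem}

\begin{proof}
If there is no compatible bundle, then there is no colouring and both sides vanish. Otherwise Lemma \ref{index}(iii) gives $\kappa_0=0$ and $2m-d=\deg\Phi$. The second assertion is now Proposition \ref{chart}(i).

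Let $\deg\Phi=0$, and let $A=\{\pm1\}^N\subset\UU(N)$. Write $H^*(BA)=\F[\eta_1,\dots,\eta_N]$ and $X_i=\eta_i^2$. All classes in \eqref{euler} have equivariant extensions, and the equivariant integral has degree zero. So it equals $[\Phi]$. We compute it by the localization theorem for $A$ with coefficients in $\F$ \cite{AP}.

The space $\widetilde M(\Phi)$ consists of the compatible homomorphisms from the orbifold fundamental group to $\UU(N)$. A homomorphism is fixed by $A$ exactly when it is diagonal. The group is generated by meridians, and a diagonal homomorphism is the same as a colouring $c$. At such a point $E=L_1\oplus\dots\oplus L_N$, and
\[
 \su(E)=\R^{N-1}\oplus\bigoplus_{i<j}L_i\otimes L_j^*.
\]
The first summand is the invariant part. It has no deformations and no obstructions, because $b^1(S^4)=b^+(S^4)=0$. So $c$ is a transverse isolated zero of $s:U^A\to V^A$.

The bundle $L_i\otimes L_j^*$ has non-trivial isotropy exactly along $\Phi_{ij}(c)$. By Lemma \ref{index}(iii), its complex index is $\frac12\chi(\Phi_{ij}(c))-1$, and the framing adds $1$. Hence the virtual representation $T_cU-V$ is the sum, over $i<j$, of $\chi(\Phi_{ij}(c))$ copies of the real character with Euler class $\eta_i+\eta_j$. The class $x_p$ restricts to $X_{c(p)}$. The contribution of $c$ is therefore
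\[
 \frac{\prod_pX_{c(p)}}{\prod_{i<j}(\eta_i+\eta_j)^{\chi(\Phi_{ij}(c))}}.
\]
Since $(\eta_i+\eta_j)^2=X_i+X_j$, this is the term of \eqref{RW-formula}.
\end{proof}

\subsection{Proof of the Skein Triangle}

We first show that spherical cuts do not contribute to Proposition \ref{package}(ii). Over a face broken along such a cut, the perturbations and the sections for the dots are taken to depend only on the outer piece.

\begin{lemma}\label{spherical}
Consider a moduli space of dimension at most one over a family of metrics, possibly cut down by dots. For generic choices, it has no limit point over a face broken along a sphere $S_j$.
\end{lemma}

\begin{proof}
By Lemma \ref{pieces}, the bifold $S_j$ has a unique flat connection. It is non-degenerate, and its stabilizer has dimension $h^0=(N-1)^2$ or $h^0=(N-2)^2+1$. In a limit, the ball $Z_j$, its neck and their bubbles together determine a compatible bundle on $(S^4,\Psi)$ with non-negative energy. By Proposition \ref{psi}, its index $i$ is at least $-(N-2)^2$. Thus $i+h^0\geq1$.

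The total index is the index on the outer piece plus $i+h^0$, and the face has codimension at least one. So the outer solution lies in a moduli space of negative dimension. This solution is irreducible, since the outer piece has an end modelled on $T^3$. Hence that moduli space is empty for generic choices.
\end{proof}

Fix one crossing. Let $f_j:\fC(K_j)\to\fC(K_{j+1})$ be the cobordism map. Let $g_j$ be the map of the interval of metrics whose ends are broken along $Y_{j+1}$ and $S_{j+1}$. By Lemma \ref{spherical}, it is a null-homotopy of $f_{j+1}f_j$. The interval of metrics on $Z^\sharp$ gives an element $\phi\in\fC(\Gamma_j)$, which is a cycle by the same lemma. The pentagon \eqref{pentagon} shows that $f_{j+2}g_j+g_{j+1}f_j$ induces the map $\Theta([\phi],\cdot)$ in homology. By Lemmas \ref{pieces}(ii) and \ref{locality}, the map $\Theta([C],\cdot)$ is the identity. Theorem \ref{triangle} therefore follows from Lemma \ref{detection} and the next result.

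\begin{prop}\label{identity}
We have $[\phi]=[C]$ in $\Is(\Gamma_j)$.
\end{prop}

\begin{proof}
A monomial $z$ in the generators of $H^*(R)$ determines a set of dots on $C$. Let $\epsilon_z:\Is(\Gamma_j)\to\F$ be the map of $\overline C$ with these dots. The framed flat connections on $C\cup\overline C$ form the non-degenerate space $R$. By \eqref{degree} their formal dimension is $4N-4=\dim R$, so they are regular. Proposition \ref{chart} gives
\[
 \epsilon_z([z'C])=\int_Rzz'\qquad\text{whenever }\deg(zz')\leq4N-4.
\]
For a monomial basis of $H^*(R)$, the matrix $\epsilon_z([z'C])$ is thus block triangular, and it is invertible by Poincar\'e duality. Also $\dim\Is(\Gamma_j)\leq\dim H^*(R)$, by Lemma \ref{small-webs} and Proposition \ref{package}(iii). Hence the maps $\epsilon_z$ with $\deg z\leq4N-4$ separate the elements of $\Is(\Gamma_j)$. It remains to prove that $\epsilon_z([\phi])=\int_Rz$ for these $z$.

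The number $\epsilon_z([\phi])$ counts solutions on $(\R\times T^3)\#(S^4,\Psi)$, cut down by $z$, over an interval of metrics broken along $S_{j+1}$ and $S_{j+2}$ at its ends. The connected sum is formed in $\overline C$. By Lemma \ref{spherical}, this number does not change when we vary the interval of metrics, the perturbations or the sections. So we may use the family $g_t$ of Subsection \ref{metric}, with a long neck for the connected sum. The relevant energy is determined by
\[
 4N(\kappa-\tfrac18)=\deg z-(4N-4).
\]
As the neck is stretched, the summand $(S^4,\Psi)$ carries energy at least $\frac18$ in any limit. This also holds when $t$ tends to $0$ or $1$. So there are no solutions if $\deg z<4N-4$.

Let $\deg z=4N-4$. Then all the energy lies on the side of $\Psi$. There is no bubbling, no trajectory breaks off at the $T^3$ ends, and the solutions converge to $\theta$ on $\R\times T^3$. As explained in Section \ref{gluing}, they therefore have a preferred framing at the base point. Thus $h$ is defined near the moduli space, and the line bundles of the dots are pulled back from $R$ by $h$. Since there is no bubbling, we may cut down by $h^*\zeta$, where $\zeta$ is a generic section of the sum of the corresponding line bundles on $R$. Modulo $2$, the number of zeros of $\zeta$ is $\int_Rz$.

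The zeros of $\zeta$ have angles strictly between $0$ and $\frac\pi2$. As $t\to0$ or $t\to1$, the limit of the solutions on the ball around $p_0$ or $p_1$ is flat, so its angle is $0$ or $\frac\pi2$. Hence the zeros of $h^*\zeta$ lie over a compact interval $J\subset(0,1)$ which is independent of the long neck. By Proposition \ref{psi}, the solutions over $J$ are obtained by gluing regular solutions. They form a manifold diffeomorphic to $J\times\widetilde M$, on which $h$ is $C^1$-close to the map of Subsection \ref{holonomy}. By Proposition \ref{degree-one}, every zero of $\zeta$ has an odd number of transverse preimages. The count is therefore $\int_Rz$.
\end{proof}

\begin{cor}\label{cube}
Let $K$ have $n$ chosen crossings of thin edges. There is a filtered complex with homology $\Is(K)$ whose first page is
\[
 E_1=\bigoplus_{v\in\{1,2\}^n}\Is(K_v).
\]
The differential $d_1$ is the sum of the zip and unzip maps in the cube of resolutions of $\overline K$.
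\end{cor}

\begin{proof}
On the sum of the complexes $\fC(K_v)$, $v\in\{0,1,2\}^n$, add to the Floer differentials the maps of all the families $G_{vw}$. By Proposition \ref{package}(ii) and Lemma \ref{spherical}, the result is a differential. Each product of intervals $J\subset\{0,1,2\}^n$ determines a subquotient complex $\fC[J]$. If one factor of $J$ is $\{0,1,2\}$, then $\fC[J]$ is acyclic. To see this, filter by the sum of the other coordinates and apply Lemma \ref{detection}.

Taking $J=\{1,2\}^{i-1}\times\{0,1,2\}\times\{0\}^{n-i}$ gives a quasi-isomorphism
\[
 \fC[\{1,2\}^{i-1}\times\{0\}^{n-i+1}]\to\fC[\{1,2\}^{i}\times\{0\}^{n-i}].
\]
So $\fC(K)$ is quasi-isomorphic to $\fC[\{1,2\}^n]$, which we filter by $|v|$.
\end{proof}

\section{Planar Webs and the Spectral Sequence}\label{proofs}

\subsection{The Filtration}

For a planar web $\Gamma$, let $F_d\Is(\Gamma)$ be spanned by the classes of planar foams from $\emptyset$ to $\Gamma$ of degree at most $d$. At this point we know neither that these subspaces exhaust $\Is(\Gamma)$ nor that their intersection is zero.

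\begin{lemma}\label{lower-bound}
Sending $[\Phi]$ to the class of $\Phi$ defines a surjection $\gr\Is(\Gamma)\to\cF(\Gamma)$, which is natural with respect to planar foams. In particular, $\dim\Is(\Gamma)\geq\dim\cF(\Gamma)$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a linear combination of foams of degree $d$. Suppose that $[\Phi]=[\Phi']$, where $\Phi'$ is a combination of foams of smaller degree. For every planar foam $\Phi''$ from $\Gamma$ to $\emptyset$ of degree $-d$, Theorem \ref{evaluation} gives
\[
 \langle\Phi''\Phi\rangle=[\Phi''\Phi]=[\Phi''\Phi']=0.
\]
Hence $\Phi$ vanishes in $\cF(\Gamma)$, and the map is well defined. It is surjective and natural by construction.
\end{proof}

Call $\Gamma$ \emph{good} if $\dim\Is(\Gamma)=\dim\cF(\Gamma)$. For a good web the filtration is finite, it runs from $0$ to $\Is(\Gamma)$, and $\gr\Is(\Gamma)=\cF(\Gamma)$. So Theorem \ref{planar} asserts that all planar webs are good. The webs of Lemma \ref{small-webs} are good by Proposition \ref{package}(iii).

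\begin{lemma}\label{invert}
Let $W_1,\dots,W_m$ be planar tangles with the same ends, such that all the webs $W_i\cup\overline{W_j}$ are good. Let $\mu$ be a matrix of linear combinations of planar foams between them. Suppose that $\mu$ has degree zero after shifting the gradings of the $W_i$, and that it is the identity in the Robert--Wagner theory. Then there is a matrix $\nu$ of foams of degree at most zero with the following property. For every tangle $U$, planar or not, $\mu$ and $\nu$ induce inverse automorphisms of $\bigoplus_i\Is(W_i\cup U)$.
\end{lemma}

\begin{proof}
Regard a foam from $W_j$ to $W_i$ as a foam in a ball with boundary $W_i\cup\overline{W_j}$. By goodness, the entries of $\mu$ have the same classes as those of $1+\mu'$, where $\mu'$ consists of foams of negative degree. For large $k$, the entries of $(\mu')^k$ have such low degree that their classes vanish. By Lemma \ref{locality}, we can take $\nu=1+\mu'+\dots+(\mu')^{k-1}$.
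\end{proof}

\begin{cor}\label{easy-moves}
\begin{itemize}
\item[(i)] The decompositions (i), (ii) and (iii) of Theorem \ref{MOY} hold for $\Is$ in every web.
\item[(ii)] Let the planar tangle $W'$ be a direct summand of $W$ in the Robert--Wagner theory. If the double of $W'$ and the planar web $W\cup U$ are good, then $W'\cup U$ is good.
\end{itemize}
\end{cor}

\begin{proof}
For (i), apply Lemma \ref{invert} to the two composites of the inclusions and projections. The relevant doubles are the empty web, a circle, two circles, and a circle with two digons.

For (ii), let $\alpha$ and $\beta$ be the inclusion and the projection, and let $\nu$ invert $\beta\alpha$. Then $\nu\beta$ is a filtered left inverse of $\alpha:\Is(W'\cup U)\to\Is(W\cup U)$. So the filtration of $\Is(W'\cup U)$ runs from $0$ to the whole space, and $\gr\alpha$ is injective. As a map to $\gr\Is(W\cup U)=\cF(W\cup U)$, it factors through the surjection of Lemma \ref{lower-bound}. That surjection is therefore injective.
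\end{proof}

\subsection{The Square Relation}

The representation space of the double of $\Sq$ is singular in general, so the preceding argument does not apply to the square. We use the skein triangle instead.

\begin{prop}\label{square}
For every tangle $U$,
\[
 \Is(\Sq\cup U)\cong\Is(\Id_2\cup U)\oplus\Is(\Mg_2\cup U).
\]
\end{prop}

\begin{proof}
Let $\alpha:\Id_2\oplus\Mg_2\to\Sq$ and $\beta$ be the inverse isomorphisms of Theorem \ref{MOY}(iv). The webs obtained by gluing two of the summands are two circles, a theta graph, and a circle with two digons. These are good, so Lemma \ref{invert} gives an inverse $\nu$ of $\beta\alpha$. Then $e=1+\alpha\nu\beta$ acts on each space $\Is(\Sq\cup U)$ as an idempotent, whose kernel is isomorphic to the right hand side. We must show that $e$ acts as zero.

Let $\Sq^\parallel$ be obtained from $\Sq$ by replacing $B$ with the oriented smoothing, and take $U=\overline{\Sq^\parallel}$. The web $\Sq\cup U$ is planar, and it reduces to the empty web by removing digons and a circle. So it is good. By Lemma \ref{lower-bound}, the kernel of $e$ has dimension at least
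\[
 \dim\cF(\Id_2\cup U)+\dim\cF(\Mg_2\cup U)=\dim\cF(\Sq\cup U).
\]
Hence $e=0$ in this case.

Next take $U=\overline{\Sq^\times}$. The only crossing of $\Id_2\cup U$ is a kink, so this web is isotopic to a planar theta web. The web $\Mg_2\cup U$ is a quadrilateral with its two diagonals, which is isotopic to a planar tetrahedron. Their Floer homology groups have dimensions $N(N-1)$ and $N(N-1)(N-2)$. Lemma \ref{K33} and Proposition \ref{package}(iii) now show that $e=0$ in this case too.

Apply Theorem \ref{triangle} to the copy of $B$ in the second half of $\Sq\cup\overline\Sq$. The maps in the triangle are induced by foams supported in that half, so they commute with $e$. Thus the images of $e$ form an exact triangle. Two of its terms vanish, and so does the third. Applying $e$ to the class of the product foam on $\Sq$, we find that $[e]=0$ in $\Is(\Sq\cup\overline\Sq)$. By Lemma \ref{locality}, $e$ acts as zero for every $U$.
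\end{proof}

The same proof applies to the square with left and right exchanged. Call a diagram \emph{annular} if all its edges run counterclockwise around a point of the plane.

\begin{prop}\label{annular}
Every annular planar web is good.
\end{prop}

\begin{proof}
For a word $w$, put $t(w)=\dim\Is(\widehat w)-\dim\cF(\widehat w)$. We check the hypotheses of Lemma \ref{trace}. Cyclic invariance and the commutation relation come from isotopies. The relation for $B_i^2$ is a digon relation. The word $B_iB_{i+1}B_i$ contains $\Sq$. In both theories, it decomposes into $B_i$ and a tangle which merges three strands and splits them again. The same holds for $B_{i+1}B_iB_{i+1}$, and the two tangles with three merged strands are isomorphic by Theorem \ref{MOY}(iii) and Corollary \ref{easy-moves}(i). Finally, $t$ vanishes on words without a repeated letter, again by Corollary \ref{easy-moves}(i). So all the webs $\widehat w$ are good.

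Let the \emph{block} $B_{[k]}$ merge $k$ adjacent thin strands into one edge and split it again. Its double is good by Corollary \ref{easy-moves}(i). By parts (ii), (iii) and (iv) of Theorem \ref{MOY}, the block $B_{[k+1]}$ is a summand of $B_{[k]}B_kB_{[k]}$. By induction, every block is a summand of a word. Applying Corollary \ref{easy-moves}(ii) to one block at a time, we see that the closure of any product of blocks is good.

Given an annular planar web, insert digons in each edge until the middle of the edge is split into thin strands. This multiplies the dimensions of $\Is$ and $\cF$ by the same positive integer, and the result is the closure of a product of blocks.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{theorem}\label{main-webs}
Let $K$ be an annular diagram of an oriented web in which only thin edges cross. There is a spectral sequence from $\KR_N(\overline K)$ to $\Is(K)$.
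\end{theorem}

\begin{proof}
Apply Corollary \ref{cube} to all the crossings. By Proposition \ref{annular}, every $K_v$ is good. Shift the filtration of $\Is(K_v)$ down by $|v|$. Since the zip and the unzip have degree $1$, the differential $d_1$ then preserves the filtration. By Lemma \ref{lower-bound}, $(\gr E_1,\gr d_1)$ is the Khovanov--Rozansky complex of $\overline K$. Now apply Lemma \ref{two-filtrations}.
\end{proof}

Every link is a closed braid, so this proves Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{coloured} and Theorem \ref{planar}]
Take a diagram of $K$. No vertex is a source or a sink, so after a planar isotopy the edges run counterclockwise near all the vertices. Alexander's procedure for braiding a link then makes the diagram annular. It throws arcs over or under the rest of the diagram, and so it uses only Reidemeister moves and vertex slides.

Next, insert digons which split each edge into thin strands. Slide the new vertices along the edge until all crossings involve thin strands only. Call the resulting diagram $K'$. By Corollary \ref{easy-moves}(i) and Subsection \ref{KR-review}, passing from $K$ to $K'$ multiplies $\dim\Is(K)$ and $\dim\KR_N(\overline K)$ by the same positive integer. Theorem \ref{main-webs} for $K'$ gives Corollary \ref{coloured}.

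For a planar web $\Gamma$, the corollary says that $\dim\Is(\Gamma)\leq\dim\cF(\Gamma)$. So $\Gamma$ is good, and Theorem \ref{planar} follows from Lemma \ref{lower-bound}.
\end{proof}

\section{Instanton Corrections and Chebyshev Polynomials}\label{deformation}

\subsection{The Unknot}

Let $P(x)$ be the characteristic polynomial of the dot acting on the Floer homology of the thin unknot. It has degree $N$. Let $\epsilon_m\in\F$ be the invariant of the thin sphere with $m$ dots. By Theorem \ref{evaluation}, $\epsilon_m=0$ for $m<N-1$ and $\epsilon_{N-1}=1$. The numbers $\epsilon_m$ satisfy the linear recurrence given by $P$, and therefore
\begin{equation}\label{spheres}
 \sum_{m\geq0}\epsilon_mx^{-m-1}=\frac1{P(x)}.
\end{equation}

\begin{prop}\label{polynomial}
We have $P(u+u^{-1})=u^N+u^{-N}$.
\end{prop}

\begin{proof}
We compute $\epsilon_{N-1+i}$ for $0\leq i\leq N$. The relevant energy is $i/2N\leq\frac12$. Close up the cylinder to form $\Omega\times T^2$, where $\Omega$ is a long flat torus. The complex $\fC(\emptyset)$ has one generator, with only scalar automorphisms. So the count on this closed manifold is again $\epsilon_{N-1+i}$.

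The count splits according to the degree $l$ of the eigenline bundle on the sphere, and each summand is an isotopy invariant. A rotation of $\R^4$ which reverses the orientation of the sphere exchanges $l$ and $-l$. Hence only $l=0$ contributes modulo $2$. On $(S^4,S^2)$ the energy is congruent to $l/2$ modulo $\Z$, by the Chern--Weil formula of \cite{KM1}. Thus, when $l=0$ and the neck around the sphere is stretched, the limit on $S^4$ is flat. All the energy then lies on $\Omega\times T^2$, where energies belong to $\frac1N\Z$. It follows that $\epsilon_{N-1+i}=0$ for odd $i$.

Let $i=2k$, and let $M_k$ be the moduli space of energy $k/N$ on $\Omega\times T^2$. It is compact because $k<N$. Its elements are irreducible because $\Omega$ is long, and hence they are regular because the metric is flat. Let $\mathbb E$ be the bundle on $M_k$ with fibre $E_y\otimes\mathcal D^{-1}$, where $y$ is the point at which the sum is formed. Gluing identifies our moduli space with the projective bundle of $\mathbb E$. So $\epsilon_{N-1+2k}$ is the integral over $M_k$ of the Segre class $s_{2k}(\mathbb E)$.

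By Donaldson's theorem \cite{DK}, $M_k$ consists of holomorphic bundles which are stable on the generic fibre. They have fixed determinant on the fibres, and are taken modulo line bundles from $\Omega$. Their duals have degree $-1$ on the fibres. For $k<N$, Bridgeland's theorem \cite[Theorem 1.1]{Br} shows that these duals are precisely the fibrewise Fourier--Mukai transforms of the sheaves $I_Z\otimes\Lambda$. Here $\Lambda$ is a fixed line bundle of degree $N$ on the dual torus $\widehat T^2$, and $Z$ is a subscheme of length $k$ of the abelian surface $\Omega\times\widehat T^2$. Thus $M_k$ is the Hilbert scheme of $k$ points on this surface.

For this family, $\mathcal D$ is a power of the determinant of the derived fibre of $I_Z$ at a point. It is trivial, since the subschemes which contain the point form a subset of codimension two. The fibre of $E^*$ at a point is the cohomology of $I_Z\otimes\Lambda$ along a fibre $F$, after a twist of degree zero. Hence, in topological $K$-theory,
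\[
 \mathbb E^*=\CC^N+\alpha^{[k]},\qquad\alpha=-[\Lambda|_F],
\]
where $\alpha^{[k]}$ is the tautological class. The class $\alpha$ has rank $0$, $c_1(\alpha)^2=0$ and $c_2(\alpha)=N$. Marian, Oprea and Pandharipande computed the Segre integrals of tautological classes on surfaces with trivial canonical class \cite[Theorem 1]{MOP}. For a class of rank $0$ with $c_1^2=0$ on an abelian surface, their formula is
\[
 \sum_kz^k\int s_{2k}(\alpha^{[k]})=(1+t)^{-c_2(\alpha)},\qquad z=t(1+t).
\]
Put $z=x^{-2}$ and $x=u+u^{-1}$. Modulo $2$ we have $t=u^2/(1+u^2)$, and so $x^{-1}(1+t)^{-1}=u$. Equation \eqref{spheres} becomes $1/P=u^N+O(u^{2N+1})$, that is, $P=u^{-N}+O(u)$. Since $P(u+u^{-1})$ is symmetric under $u\mapsto u^{-1}$, the proposition follows.
\end{proof}

\subsection{The Second Page}

We compare $\Is$ with $\cF_P$ by means of the diagrammatic Soergel category $\mathcal S_n$ with polynomial ring $\F[x_1,\dots,x_n]$ \cite{EK,EW}. Its objects are the words in $B_1,\dots,B_{n-1}$, and its morphisms are planar diagrams modulo local relations. We need two facts about it.
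\begin{itemize}
\item[(a)] Diagrams determine foams with $n$ sheets, and the relations hold in the equivariant Robert--Wagner theory. Polynomials correspond to dots, and univalent vertices correspond to the zip and the unzip. This assignment is due to Mackaay and Vaz \cite{MV}. The form which we use follows from \cite[Section 6]{MSV}, \cite[Section 3]{QR} and \cite[Section 4]{RW}.
\item[(b)] The space $\Hom(\emptyset,w)$ is a free module over $\F[x_1,\dots,x_n]$, whose graded rank is the coefficient of the identity in the corresponding product of Kazhdan--Lusztig generators \cite[Section 6]{EW}. In particular, every closed diagram is equal to a polynomial.
\end{itemize}
A diagram in a disc with boundary word $w$ gives a foam from $\emptyset$ to $\widehat w$, whose sheets are $n$ nested cups.

\begin{lemma}\label{spanning}
The map $\Hom(\emptyset,w)\to\cF(\widehat w)$ is surjective.
\end{lemma}

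\begin{proof}
The cokernel is an additive functor of $w$, and rotating the disc shows that its dimension $t(w)$ is cyclically invariant. The relations in Lemma \ref{trace} lift to isomorphisms between direct sums in $\mathcal S_n$. If $w$ has no repeated letter, then $\cF(\widehat w)$ is spanned by the inclusions in Theorem \ref{MOY}(i) and (ii). These are composed of dotted cups and zips, so $t(w)=0$. Now apply Lemma \ref{trace}.
\end{proof}

\begin{lemma}\label{exact-relations}
The relations of $\mathcal S_n$ hold for $\Is$.
\end{lemma}

\begin{proof}
Let $r$ be a relation with boundary word $w$, regarded as a combination of foams of degree $d$ from $\emptyset$ to $\widehat w$. By Lemma \ref{locality}, it suffices to show that $[r]=0$. By (a), we have $[r]\in F_{d-1}$. Suppose that $[r]$ has a non-zero leading term in degree $d'<d$. Some foam $\Phi$ of degree $-d'$ pairs non-trivially with this term, and then $[\Phi r]=1$. By Theorem \ref{evaluation}, $d-d'\geq4$. By Lemma \ref{spanning}, it is therefore enough to check that the degree of each relation exceeds the lowest degree in $\Hom(\emptyset,w)$ by at most $2$.

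We use the presentation in \cite[Section 5]{EW}. Relations which only slide distant letters past other parts of a diagram are isotopies of foams. The others, apart from the Zamolodchikov relation, appear in the following table. Here $s$ and $t$ are adjacent letters, and the last row is computed from (b).
\[
\begin{array}{l|ccccccc}
 \text{boundary word}&\emptyset&s&ss&ssss&tstst&ststst&sststst\\\hline
 \text{degrees of relations}&2&-1&0,\,2&-2&1&0&-1\\
 \text{lowest degree}&0&1&0&-2&1&0&-1
\end{array}
\]
The Zamolodchikov relation equates two maps of degree $0$ between reduced words for the longest element of $S_4$. When such a word is expanded in the Kazhdan--Lusztig basis, all coefficients lie in $\Z+\Z(q+q^{-1})$. (Up to symmetry and commutation, the words to check are $121321$, $212321$ and $132132$.) So the lowest degree in this case is at least $-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chebyshev}]
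Both $\Is(\widehat w)$ and $\cF_P(\widehat w)$ are filtered with associated graded space $\cF(\widehat w)$. By Lemma \ref{spanning}, $\Hom(\emptyset,w)$ maps onto each of them. By the same lemma, applied to foams turned upside down, the elements of $\Hom(w,\emptyset)$ separate the points of each of them. So each space is the quotient of $\Hom(\emptyset,w)$ by the kernel of a pairing with $\Hom(w,\emptyset)$.

By (a), (b) and Lemma \ref{exact-relations}, either pairing can be computed by reducing the composite diagram to a polynomial, and then evaluating $n$ disjoint dotted spheres. Both evaluations are multiplicative under disjoint union. They agree on dotted spheres, because \eqref{spheres} also holds for the specialization of \eqref{RW-formula} at $P$. Hence the two pairings are equal. We obtain isomorphisms $\Is(\widehat w)\cong\cF_P(\widehat w)$ which commute with zips and unzips. The theorem now follows from Corollary \ref{cube} and Proposition \ref{polynomial}.
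\end{proof}

\section{Kuranishi Charts and Gluing}\label{gluing}

It remains to prove Proposition \ref{chart}. Write $\check X=(S^4,\Phi)$. Let $\check X_\tau$ be the connected sum of $\R\times T^3$ and $\check X$, formed at a point $y\in\check X\setminus\Phi$ other than the base point, with a neck of length $\tau$. The invariant $[\Phi]$ can be computed on $\check X_\tau$ for any $\tau$. By the additivity of the index, it counts solutions of energy
\[
 \kappa=\kappa_0+\frac{2m-d}{4N}.
\]

\subsection{Limits of Solutions}

A sequence of solutions of energy $\kappa$ with $\tau\to\infty$ has a subsequence which converges weakly on both summands. The energy on the side of $\check X$, including bubbles and the neck, is non-negative and lies in $\kappa_0+\frac12\Z$. The energy on the other side is non-negative and lies in $\frac1N\Z$. Hence $\kappa=\kappa_0$ or $\kappa\geq\kappa_0+\frac1N$. For all other values of $\kappa$, the moduli space is empty when $\tau$ is large, and it remains empty after a small perturbation. This proves part (i).

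Now let $\kappa=\kappa_0$. No energy is lost in the limit, so the sequence converges strongly to $\theta$ on $\R\times T^3$ and to an instanton of energy $\kappa_0$ on $\check X$. For large $\tau$, the moduli space on $\check X_\tau$ is therefore compact even before it is cut down.

Fix a fibre $T^2$ in $\R\times T^3$ and a point $y'$ on it. On a neighbourhood of this fibre, all the solutions lie in a small contractible neighbourhood of the irreducible connection $\theta$. Over this set of connections, the bundle with fibre $E_{y'}\otimes\mathcal D^{-1}$ is trivial. Parallel transport through the neck turns a trivialization into a framing at the base point of $\check X$. With this framing, $\ell_p\otimes\mathcal D^{-1}$ is the pull-back of the tautological bundle on $\CP^{N-1}$. So the class of the dot is $x_p$. This is the framing used in Proposition \ref{identity}.

\subsection{The Chart}

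Choose a ball in $\check X\setminus(\Phi\cup\{y\})$, a self-dual form $\omega$ supported in it, and a path from the base point to its centre which avoids $\Phi$ and $y$. Let $A$ be a framed connection. Parallel transport along the path and then along radii turns an element of $\su(N)$ into a section of $\su(E)$ over the ball. Multiplying by $\omega$ gives a self-dual form with values in $\su(E)$.

A smooth form which is orthogonal to all such forms is zero. Since $\widetilde M(\Phi)$ is compact, finitely many choices therefore span the cokernel of $d_A^+$ for every $A\in\widetilde M(\Phi)$. They give a representation $V=\su(N)^k$ and an equivariant family of linear maps $\sigma_A:V\to\Omega^+(\su(E))$. Let $U$ be a small invariant neighbourhood of $\widetilde M(\Phi)\times\{0\}$ in the space of framed solutions of
\begin{equation}\label{thickened}
 F_0^+(A)+\sigma_A(v)=0,
\end{equation}
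and put $s(A,v)=v$. The linearization of \eqref{thickened} is surjective on $U$, so $U$ is a manifold. The statements about $s^{-1}(0)$ and $ds$ hold by construction.

The term $\sigma_A(v)$ involves only a compact subset of $\check X\setminus\{y\}$. It is defined without a framing if we regard $v$ as an element of $k$ copies of the fibre of $\su(E)$ at the base point. So \eqref{thickened} makes sense on $\check X_\tau$. The constant solution $\theta$ on $\R\times T^3$ is regular and isolated, and it has only scalar automorphisms. We may therefore apply the gluing theorem for regular solutions \cite[Section 7.2]{DK}, \cite[Chapter 4]{Don}. Its proof is unaffected by the finite dimensional term $\sigma_A(v)$, which is supported away from the neck.

Let $U'$ be a relatively compact neighbourhood of $s^{-1}(0)$ in $U$. For large $\tau$, gluing gives a diffeomorphism from $U'$ onto an open set of regular solutions of \eqref{thickened} on $\check X_\tau$. The framing serves as the gluing parameter. By the strong convergence established above, this open set contains all the ASD connections. As $\tau\to\infty$, the function $v$ and the maps to $\CP^{N-1}$ on the glued solutions converge uniformly to the original ones on $U'$.

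Thus $U'$, with a map to $V$ close to $s$, is a finite dimensional reduction of the ASD equation on $\check X_\tau$ near its compact set of solutions. For a small generic perturbation of the equation, the moduli space is the transverse zero set of a nearby map $U'\to V$. Its fundamental class modulo $2$ is dual to $s^*\mathrm{Th}(V)$. Evaluating $\prod_px_p$ on this class gives \eqref{euler}. \qed

\end{document}
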